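\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Di}{\Delta_\infty}
\newcommand{\Dh}{\Delta_\infty^h}
\newcommand{\Ub}{\bar U}
\newcommand{\Vb}{\bar V}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-uniqueness for the infinity Laplacian]{Failure of comparison and uniqueness for the infinity Laplacian\\ with a smooth nonnegative source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35B51, 35J94, 35A02; Secondary: 35D40, 35J70, 35J92.}
\keywords{Infinity Laplacian, normalized $p$-Laplacian, comparison principle, strong comparison principle, viscosity solution, tug-of-war.}

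\begin{abstract}
We show that the Dirichlet problem for $\Di u=f$ can have a continuum of viscosity solutions even though $f$ does not change sign. The domain is a ball of $\R^n$, $n\geq3$, the boundary datum is zero, and $f$ is $C^\infty$ and positive except at the centre. The same holds for the normalized operator. This answers in the negative the uniqueness question left open by Peres, Schramm, Sheffield and Wilson and by Lu and Wang. We also prove non-uniqueness for the normalized $p$-Laplacian with a smooth sign-changing source, for all $p\neq2$ and $n\geq2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Comparison Principle for viscosity solutions of
\begin{equation}\label{eq}
\Dh u:=|Du|^{h-3}\Di u=f(x)\quad\text{in }\Omega,\qquad \Di u:=D^2u\,Du\cdot Du,
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain and $h\geq1$. For $h=3$ this is the usual $\infty$-Laplacian. For $h=1$ it is the normalized one, which governs tug-of-war games with a running payoff proportional to $-f$. Given a subsolution $u$ and a supersolution $v$, the two properties in question are the weak and the Strong Comparison Principle:
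\begin{itemize}
\item[(CP)] \emph{if $u\leq v$ on $\partial\Omega$, then $u\leq v$ in $\Omega$;}
\item[(SCP)] \emph{if $u-v$ has a nonnegative maximum in $\Omega$, then $u-v$ is constant.}
\end{itemize}

Bardi and Goffi \cite{BG} proved Strong Maximum and Minimum Principles for a large class of degenerate elliptic operators, which contains $\Dh$. For equations of Hamilton-Jacobi-Bellman form they deduced (SCP) and (CP) with an arbitrary continuous source. They also pointed out that, in the absence of strict monotonicity in $u$, the minimal conditions for (CP) are not known. Equation \eqref{eq} is a basic test case. For $h=1,3$ its Dirichlet problem has a unique solution if $f\equiv0$ and if $\inf f>0$, and may have several if $f$ changes sign. The intermediate case $f\geq0$ was left open in \cite{PSSW,LW1}. Our main result shows that a single zero of $f$ is enough to destroy comparison. We denote by $B$ the open unit ball.

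\begin{thm}\label{main}
Let $n\geq3$ and $h\geq1$. There exist $f\in C^\infty(\overline B)$ with
\[
f(0)=0,\qquad f>0\quad\text{in }\overline B\setminus\{0\},
\]
a nonempty open interval $I$, and viscosity solutions $u_c\in C(\overline B)$, $c\in I$, of $\Dh u=f$ in $B$ such that
\begin{equation}\label{family}
u_c=c\ \text{ on the boundary},\qquad u_c(0)=0,\qquad u_c\leq u_{c'}\ \text{ if }c<c'.
\end{equation}
\end{thm}

The functions $u_c-c$ vanish on $\partial B$ and take different values at the origin. Moreover, for $c<c'$ the nonconstant function $u_c-u_{c'}$ attains its maximum $0$ at the origin. This gives the following.

\begin{cor}[Non-uniqueness]
For this source $f\geq0$ the problem $\Dh u=f$ in $B$, $u=0$ on $\partial B$, has a continuum of viscosity solutions. Both {\upshape(CP)} and {\upshape(SCP)} fail for pairs of continuous solutions.
\end{cor}

Our second result concerns the normalized $p$-Laplacian
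\[
\Delta_p^Nu:=\Delta u+(p-2)|Du|^{-2}\Di u,\qquad 1<p<\infty,
\]
the operator of tug-of-war with noise \cite{PS}. It is uniformly elliptic, so one might expect uniqueness for every source. This is true only in the linear case.

\begin{thm}\label{second}
Let $n\geq2$ and $1<p<\infty$, $p\neq2$. There is $f\in C^\infty(\overline B)$ such that the problem $\Delta_p^Nu=f$ in $B$, $u=0$ on $\partial B$, has at least two viscosity solutions in $C(\overline B)$.
\end{thm}

The source in Theorem \ref{second} changes sign. The two theorems show that the Bellman structure in the comparison results of \cite[Section 4]{BG} cannot be replaced by the validity of the Strong Maximum and Minimum Principles, even for uniformly elliptic operators and smooth data.

To prove Theorem \ref{main} we construct a subsolution $V$ and a supersolution $U\geq V$ that touch only at the origin. The key observation is that the effect of a source concentrated on thin tubes depends on the direction of the gradient. If the gradient runs along the tubes, the source acts much more strongly than its average suggests. If the gradient crosses them, a tiny correction absorbs the source. So, wherever $DU$ and $DV$ are linearly independent and $\Di V>0$, the inequalities $\Dh U\leq f\leq\Dh V$ can be achieved by small oscillating corrections. The two gradients cannot be independent everywhere, since $U$ has a minimum on each compact level set of $V$. We therefore start from functions whose gradients are parallel only on a line, and which need no correction near that line.

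Uniqueness for $f\equiv0$ is Jensen's theorem \cite{J}. For other comparison results without strict monotonicity see \cite{BB,KK,BG} and the references therein. Peres, Schramm, Sheffield and Wilson \cite{PSSW} proved uniqueness for $h=1$ when $f$ is uniformly continuous and bounded away from zero, and gave a planar counterexample with a Lipschitz source of variable sign. They also found a game with nonnegative running payoff and no value on an infinite graph; our construction does not use that example. Lu and Wang \cite{LW1,LW2} developed the PDE theory for $h=3$ and $h=1$. Armstrong and Smart \cite{AS} proved that, for $h=1$, uniqueness holds with source $f+c$ for all but countably many constants $c$. See also \cite{L}. To our knowledge the case $f\geq0$ had remained open in every dimension $n\geq2$. For $\Delta^N_p$ uniqueness is known when $f$ vanishes identically or has a strict sign, and the sign-changing case was open; see \cite{PS,KMP,APR}.

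The use of fast oscillations at separated scales is borrowed from Nash's corrugations \cite{Nash} and from homogenization \cite{E}. A precedent for non-uniqueness caused by fine structure is Nadirashvili's example \cite{N} for linear equations with measurable coefficients. The profile in Lemma \ref{back} is suggested by Aronsson's separable $\infty$-harmonic functions \cite{A}.

Section \ref{sec:bar} reduces Theorem \ref{main} to the construction of two barriers. Section \ref{sec:inf} constructs them. Section \ref{sec:p} proves Theorem \ref{second} and lists the cases that remain open.

\section{Barriers and families of solutions}\label{sec:bar}

\subsection{Definitions and preliminaries}

We write $B_R=B(0,R)$, $r=|x|$ and $\hat x=x/r$. Our operators have the form $E(Du,D^2u)$, where $E(\xi,X)$ is nondecreasing in $X$ and continuous for $\xi\neq0$. Let $E^*$ and $E_*$ be the upper and lower semicontinuous envelopes of $E$.

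An upper semicontinuous function $u$ is a \emph{subsolution} of $E=f$ if $E^*(D\varphi,D^2\varphi)\geq f$ at each local maximum point of $u-\varphi$, for all $\varphi\in C^2$. A lower semicontinuous function is a \emph{supersolution} if $E_*(D\varphi,D^2\varphi)\leq f$ at each local minimum point. A \emph{solution} is a function with both properties.

For $\Dh$ with $h>1$ both envelopes vanish at $\xi=0$. For $h=1$ they are the largest and the smallest eigenvalue of $X$. The definitions in \cite{PSSW,BG} use fewer test functions with zero gradient, so our solutions are solutions in their sense too.

\begin{defn}
Functions $V,U\in C(\overline B_R)$ form a \emph{pinched pair} for $E=f$ if $V$ is a subsolution and $U$ is a supersolution in $B_R$, and
\[
V\leq U,\qquad V(0)=U(0)=0,\qquad \max_{\overline B_R}V<\min_{\partial B_R}U .
\]
\end{defn}

\subsection{Solutions between two barriers}

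\begin{prop}\label{perron}
Let $f\in C(\overline B_R)$ be nonnegative and let $V,U$ be a pinched pair for $\Dh u=f$. Then there are solutions $u_c\in C(\overline B_R)$, for $\max_{\overline B_R}V<c<\min_{\partial B_R}U$, that satisfy \eqref{family}.
\end{prop}

\begin{proof}
Since $f\geq0$, constants are supersolutions, and hence so is $\min\{U,c\}$. The function
\[
P(x)=c+A\,\big(r^{1+1/h}-R^{1+1/h}\big)
\]
satisfies $\Dh P=A^h(1+1/h)^h/h$ for $x\neq0$. At the origin it has Hessian $2AI$ if $h=1$, and no $C^2$ function touches it from above if $h>1$. Thus $P$ is a subsolution for large $A$. Since $U>c$ near $\partial B_R$, we also have $P\leq\min\{U,c\}$ for large $A$.

Let $u_c$ be the supremum of all subsolutions lying below $\min\{U,c\}$. It is nondecreasing in $c$, and
\[
\max\{V,P\}\leq u_c\leq\min\{U,c\}.
\]
So $u_c(0)=0$, and $u_c$ takes the boundary value $c$ continuously. By Perron's method \cite[Lemmas 4.2 and 4.4]{CIL}, the upper semicontinuous envelope of $u_c$ is a subsolution and the lower one is a supersolution. These two lemmas do not use comparison, and their proofs need only the semicontinuity of $E^*$ and $E_*$. By maximality $u_c$ equals its upper envelope. As $f\geq0$, it is then a bounded viscosity subsolution of $\Di u=0$. Such functions are locally Lipschitz \cite{CEG}. Hence $u_c$ is continuous, and it is a solution.
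\end{proof}

\section{Failure of comparison for the $\infty$-Laplacian}\label{sec:inf}

Throughout this section $n\geq3$ and $h\geq1$ are fixed.

\subsection{Two background functions}

\begin{lemma}\label{back}
There are $M,C,R_0>0$ and positive functions $\Ub,\Vb\in C^\infty(B_{R_0}\setminus\{0\})$ with the following properties.
\begin{itemize}
\item[(a)] The ratios $\Vb/(r^{M}e^{-1/r})$ and $\Ub/(r^{-M}e^{-1/r})$ lie between $1/C$ and $C$.
\item[(b)] $|D\Ub|,|D\Vb|\geq r^C\Vb$, and the first and second derivatives of $\Ub,\Vb$ are bounded by $r^{-C}\Vb$.
\item[(c)] $\Di\Vb\geq r^C\Vb^3$ everywhere, and $\Di\Ub<0$ where $|x_2|\leq2r^3$.
\item[(d)] In the set $\{|x_2|>r^3\}$ the component of $D\Vb$ orthogonal to $D\Ub$ has length at least $r^C\Vb$. In the same set there is a smooth unit vector field $\nu$, orthogonal to $D\Ub$ and $D\Vb$, with $|D\nu|\leq r^{-C}$.
\end{itemize}
\end{lemma}

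\begin{proof}
Take a nonzero $b\in C_c^\infty(\R)$. The function $b^2b'/(1+b^2)^2$ is the derivative of a nonconstant function with compact support, so its minimum is negative. After an affine change of variable in $b$, this minimum is $-1$ and is attained at $0$. Thus
\[
\Theta:=(1+b^2)^2+b^2b'\geq0,\qquad\Theta(0)=0 .
\]
Let $\beta$ be a primitive of $b$; it is bounded. Set
\[
s=\frac{x_2}{r^2},\qquad \ell=-\frac1r+\beta(s),\qquad\omega=\frac{x_1}{r},\qquad
\Vb=|\ell|^{-M}e^{\ell},\qquad\Ub=|\ell|^{M}e^{\ell+\omega}.
\]
Property (a) is clear for small $R_0$.

When $s$ lies in the support of $b$ we have $\hat x\cdot e_2=rs=O(r)$, $r^2Ds=e_2+O(r)$ and $D^2s=O(r^{-3})$. Therefore, everywhere near the origin,
\begin{equation}\label{ell}
r^2D\ell=\hat x+b(s)e_2+O(r),\qquad r^4D^2\ell=b'(s)\,e_2\otimes e_2+O(r),\qquad r^2\,\hat x\cdot D\ell=1+O(r).
\end{equation}
Both $\Vb$ and $\Ub$ have the form $e^\Phi$ with $\Phi=\ell+\lambda\log|\ell|+\iota\omega$, where $(\lambda,\iota)=(-M,0)$ for $\Vb$ and $(\lambda,\iota)=(M,1)$ for $\Ub$. Put $a=1+\lambda/\ell=1-\lambda r+O(Mr^2)$. Since $D\omega=O(r^{-1})$ and $D^2\omega=O(r^{-2})$, for $r$ small depending on $M$ we get
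\[
r^2D\Phi=a\,\big(\hat x+b(s)e_2+O(r)\big),\qquad r^4D^2\Phi=a\,\big(b'(s)\,e_2\otimes e_2+O(r)\big),
\]
where the constants in $O(r)$ do not depend on $M$. This gives (b). It also gives
\[
\Di e^\Phi=e^{3\Phi}\big(|D\Phi|^4+\Di\Phi\big)
=a^3r^{-8}e^{3\Phi}\Big(\Theta(s)-\lambda r\,(1+b(s)^2)^2+O(r)\Big),
\]
again with a constant independent of $M$. We have $\Theta\geq0$, and $\Theta(s)=O(r)$ when $|s|\leq2r$. So (c) holds once $M$ is fixed large enough and $R_0$ is small.

For (d), note that $x\cdot D\omega=0$ and that $|D\omega|=r^{-2}(r^2-x_1^2)^{1/2}\geq r$ where $|x_2|>r^3$. By \eqref{ell},
\[
|D\Ub\wedge D\Vb|\geq\tfrac12\,\Ub\Vb\,|D\omega\wedge D\ell|\geq\tfrac12\,\Ub\Vb\,|D\omega|\,|\hat x\cdot D\ell|\geq\Ub\Vb .
\]
Together with (a) and (b) this proves the first assertion. The field $X=x_2e_3-x_3e_2$ is orthogonal to $x$ and to $D\omega$. Hence
\[
Y=X-\frac{X\cdot D\ell}{x\cdot D\ell}\,x
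\]
is orthogonal to $D\ell$ and $D\omega$, and $|Y|\geq|X|\geq r^3$. By \eqref{ell}, $\nu=Y/|Y|$ has the required properties.
\end{proof}

\subsection{A source concentrated on thin tubes}

The next lemma is the main step. In a small ball it replaces $\Ub$ by a supersolution, using a source that a slight modification of $\Vb$ can absorb. The source and the modification of $\Vb$ are supported in a family of parallel slabs whose position is at our disposal.

\begin{lemma}\label{local}
Given $\theta\in(0,1/4)$, there are $k,C>1$ such that the following holds for every $x^0\neq0$ with $r_0=|x^0|$ small enough and $|x^0_2|\geq2r_0^3$, and for every $t\in\R$. Set
\[
\delta=r_0^k,\qquad L=\delta^9,\qquad\eps=\delta^{16},\qquad m=\Vb(x^0),
\]
\[
\Sigma=\Big\{x\in B(x^0,8L):\ \dist\Big(\frac{\nu(x^0)\cdot(x-x^0)}{\eps}-t,\ \Z\Big)<\theta\Big\}.
\]
Then there are $g,w\in C_c^\infty(\Sigma)$, with $g\geq0$, and $W\in C(\overline B(x^0,L))$ such that
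\begin{itemize}
\item[(i)] $W$ is a supersolution of $\Dh W=g$ in $B(x^0,L)$, $W<\Ub$ in $B(x^0,L/2)$, and $W>\Ub$ on $\partial B(x^0,L)$;
\item[(ii)] $D(\Vb+w)\neq0$ and $\Dh(\Vb+w)\geq g+r_0^Cm^h$ in $B(x^0,8L)$;
\item[(iii)] $|w|\leq\delta m$, $|W-\Ub|\leq\delta m$, and $|D^jg|\leq C_j\,m^h\delta^{-8-22j}$ for all $j\geq0$, with $C_j$ independent of $x^0$ and $t$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $C$ may change from line to line but never depends on $k$, $x^0$ or $t$. We take $k$ larger than the finitely many exponents $C$ that occur, and then $r_0$ small. In this way $r_0^{-C}\delta$ is as small as we wish.

By Lemma \ref{back}(b), $\Vb/m\in[1/2,2]$ in $B(x^0,8L)$. The operator is homogeneous of degree $h$, so we may divide $\Ub$ and $\Vb$ by $m$ and assume $m=1$. By Lemma \ref{back}(d) there are orthonormal coordinates $y$ centred at $x^0$, whose basis we again call $e_1,\dots,e_n$, such that
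\[
D\Ub(x^0)=qe_1,\qquad D\Vb(x^0)=a_1e_1+a_2e_2,\qquad\nu(x^0)=e_3,\qquad q,a_2\geq r_0^C .
\]
In the ball $\{|y|<8L\}$ both gradients differ from their values at the centre by at most $r_0^{-C}L$. We introduce three more parameters,
\[
\sigma=\delta^5,\qquad\tau=\delta^6,\qquad\rho=\tau\eps=\delta^{22},
\]
and fix an even function $\chi\in C_c^\infty((-4,4))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-2,2]$.

Let $\Lambda$ be the union of the lines parallel to $e_1$ through the points of $\eps(\Z^n+te_3)$, and let $d(y)=\dist(y,\Lambda)<n\eps$. Define
\[
g(y)=\delta^{-8}\,\chi(2|y|/L)\,\chi(2d(y)/\rho).
\]
This function is smooth and satisfies the bounds in (iii). It equals $\delta^{-8}$ where $|y|\leq L$ and $d\leq\rho$, and its support is a compact subset of
\[
T=\{|y|<2L,\ d<2\rho\}\subset\Sigma .
\]

\smallskip
\textit{Step 1: the supersolution.} Define $\phi$ on $[0,n\eps]$ by $\phi(0)=0$ and
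\[
\phi'(s)=\sigma\big(1-\chi(4s/\rho)\big)\Big(2-\frac{s}{n\eps}\Big).
\]
Then $\phi$ vanishes near $0$, $0\leq\phi'\leq2\sigma$, $0\leq\phi\leq2n\sigma\eps$, and $|\phi''(s)|+\phi'(s)/s\leq C\sigma/\rho$. For $s\geq\rho$ we have $\phi'\geq\sigma$ and $\phi''=-\sigma/(n\eps)$. Set
\[
W=\Ub+\phi(d)+5n\sigma\eps\Big(\frac{2|y|^2}{L^2}-1\Big).
\]
The inequalities between $W$ and $\Ub$ in (i) and (iii) follow from the bounds on $\phi$.

Fix a point of $\{|y|<L\}$ and a line of $\Lambda$ nearest to it. Let $\tilde d$ be the distance from that line, and let $\tilde W$ be given by the formula for $W$ with $\tilde d$ in place of $d$. Since $\phi$ is nondecreasing, the smooth function $\tilde W$ touches $W$ from above at the point. So it suffices to check that $D\tilde W\neq0$ and $\Dh\tilde W\leq g$ there. We have
\[
D\tilde W=qe_1+\phi'(d)D\tilde d+\eta,\qquad|\eta|\leq r_0^{-C}L\leq\sigma/2,
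\]
and in particular $r_0^C\leq|D\tilde W|\leq r_0^{-C}$. The Hessian of $\tilde W-\phi(\tilde d)$ is bounded by $r_0^{-C}$, because $\sigma\eps/L^2=\delta^3$. The Hessian of $\phi(\tilde d)$ has eigenvalue $0$ in the direction $e_1$, eigenvalue $\phi''$ in the direction $D\tilde d$, and eigenvalue $\phi'/\tilde d$ in the remaining directions. Hence
\[
\Di\tilde W\leq r_0^{-C}+\phi''(d)\big(\phi'(d)+\eta\cdot D\tilde d\big)^2+\frac{\phi'(d)}{d}|\eta|^2,
\]
where the terms containing $\phi$ are absent if $d=0$. The last term is at most $r_0^{-C}\sigma L^2/\rho=r_0^{-C}\delta$.

If $d\geq\rho$, the middle term is at most $-\sigma^3/(4n\eps)=-\delta^{-1}/(4n)$, so $\Dh\tilde W<0\leq g$. If $d<\rho$, it is at most $C\sigma^3/\rho=C\delta^{-7}$, so
\[
\Dh\tilde W\leq r_0^{-C}\delta^{-7}\leq\delta^{-8}=g .
\]
This proves (i).

\smallskip
\textit{Step 2: the correction of $\Vb$.} We use two terms. The first makes the $\infty$-Laplacian large on thin sheets containing the tubes. The second concentrates it further, from the sheets to the tubes.

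Let $z\in[-\eps/2,\eps/2)$ denote $y_3-t\eps$ reduced modulo $\eps$. Fix a smooth convex function $\kappa$ on $\R$ with bounded derivative and with $\kappa'\geq1$, $\kappa''\geq1$ on $[-4,4]$. Put
\[
\psi(z)=\tau\rho\,\kappa(z/\rho)\,\chi\big(4z/(\theta\eps)\big).
\]
This function is supported in $|z|<\theta\eps$ and satisfies
\begin{equation}\label{psi}
|\psi|\leq C\tau\eps,\quad|\psi'|\leq C\tau,\quad\psi''\geq-C\tau/\eps;\qquad
\psi'\geq\tau,\quad\psi''\geq\tau/\rho\quad\text{for }|z|\leq4\rho .
\end{equation}
Let $\gamma$ be the smooth $1$-periodic function with mean zero such that $\gamma''(s)=2\tau^{-1}\chi(s/\tau)-2\int_\R\chi$ for $|s|\leq1/2$. Then
\begin{equation}\label{gamma}
|\gamma|+|\gamma'|\leq C,\quad\gamma''\geq-C;\qquad\gamma''(s)\geq1/\tau\quad\text{if }\dist(s,\Z)\leq2\tau .
\end{equation}
With $\zeta_1=\chi(|y|/(2L))$ and $\zeta_2=\chi(|y|/L)$, define
\[
w=w_1+w_2,\qquad w_1=\zeta_1\,\psi(z),\qquad w_2=\delta\tau\rho\;\zeta_2\,\chi(z/\rho)\,\gamma(y_2/\eps).
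\]
Then $w\in C_c^\infty(\Sigma)$, $|w|\leq\delta$, $|Dw_1|\leq C\tau$ and $|Dw_2|\leq C\delta\tau$. The support of $w_2$ lies in the set
\[
S=\{|y|<4L,\ |z|<4\rho\}\supset T,
\]
on which $\zeta_1=1$.

\smallskip
\textit{Step 3: the subsolution inequality.} Let $\xi=D(\Vb+w)$ at a point of $\{|y|<8L\}$. Then $|\xi|\leq r_0^{-C}$, $\xi_2\geq a_2/2$, and $\xi_3=\zeta_1\psi'+O(\delta\tau)$. Thus $|\xi_3|\leq C\tau$ everywhere and $\xi_3\geq\tau/2$ in $S$. We estimate the three parts of $D^2(\Vb+w)\xi\cdot\xi$.

First, $|\xi-D\Vb|\leq C\tau$, so Lemma \ref{back}(b),(c) give $D^2\Vb\,\xi\cdot\xi\geq r_0^C$.

Next, by \eqref{psi},
\begin{align*}
D^2w_1\,\xi\cdot\xi&=\zeta_1\psi''\xi_3^2+2\psi'\xi_3\,D\zeta_1\cdot\xi+\psi\,D^2\zeta_1\,\xi\cdot\xi\\
&\geq\frac{\tau^3}{4\rho}\mathbf 1_S-r_0^{-C}\Big(\frac{\tau^3}{\eps}+\frac{\tau^2}{L}+\frac{\tau\eps}{L^2}\Big)
\geq\frac{\delta^{-4}}{4}\mathbf 1_S-r_0^{-C}\delta^2 .
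\end{align*}

Finally, $w_2$ depends on $y/L$, $z/\rho$ and $y_2/\eps$. The derivative of each of these variables in the direction $\xi$ is bounded by $r_0^{-C}/\eps$; for $z/\rho$ this follows from $|\xi_3|\leq C\tau$ and $\rho=\tau\eps$. Since $\delta\tau\rho/\eps^2=\delta^{-3}$, we get from \eqref{gamma}
\[
D^2w_2\,\xi\cdot\xi\geq\delta^{-3}\Big(\zeta_2\,\chi(z/\rho)\,\gamma''(y_2/\eps)\,\xi_2^2-r_0^{-C}\Big)\mathbf 1_S
\geq r_0^{C}\delta^{-9}\mathbf 1_T-r_0^{-C}\delta^{-3}\mathbf 1_S .
\]
In the last inequality we used that $\zeta_2=\chi(z/\rho)=1$ and $\dist(y_2/\eps,\Z)\leq2\tau$ in $T$.

When we add the three estimates, the negative terms are absorbed. Multiplying by $|\xi|^{h-3}$, we obtain
\[
\Dh(\Vb+w)\geq r_0^C\big(1+\delta^{-9}\mathbf 1_T\big)\geq r_0^C+g,
\]
which is (ii).
\end{proof}

\subsection{Gluing the local pieces}

Supersolutions can be glued by taking minima. The corrections of $\Vb$ are added, and we shift their slabs so that they do not meet.

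\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1: a covering.} For $k>1$ and small $R$, let
\[
G=\{x\in\overline B_R\setminus\{0\}:\ |x_2|\geq2r^3\},\qquad L(x)=r^{9k}.
\]
Choose a maximal family of points $x^i\in G$, $i=1,2,\dots$, such that the balls $B(x^i,L_i/6)$ are disjoint, where $L_i=L(x^i)$. The Lipschitz constant of $L$ in $B_{2R}$ tends to $0$ with $R$. So, for small $R$, the balls $B(x^i,L_i/2)$ cover $G$. The balls $B(x^i,8L_i)$ form a locally finite family in $\R^n\setminus\{0\}$, and by a volume count each of them meets at most $N$ others, with $N$ depending only on $n$.

Set $\theta=1/(7N)$ and take $k$ from Lemma \ref{local}, as large as needed below. Then take $R$ small. An index $i$ will mark the objects of that lemma at the point $x^i$, with a shift $t_i$ still to be chosen.

\smallskip
\textit{Step 2: the sets $\Sigma_i$ can be made pairwise disjoint.} Let $\pi_i(x)=\nu(x^i)\cdot(x-x^i)/\eps_i$. Suppose that $B(x^i,8L_i)$ meets $B(x^j,8L_j)$. The segment from $x^i$ to $x^j$ has length at most $20L_i$ and lies in $\{|x_2|>r^3\}$. By Lemma \ref{back}(d), the field $\nu(x)/|x|^{16k}$ has derivative at most $k|x^i|^{-C}/\eps_i$ on this segment, with $C$ independent of $k$. Hence the oscillation of the affine function $\pi_i-\pi_j$ on $B(x^i,8L_i)$ is at most
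\[
k|x^i|^{-C}L_i^2/\eps_i=k|x^i|^{-C}\delta_i^2<\theta .
\]
Consequently, once $t_j$ is fixed, $\Sigma_i$ can meet $\Sigma_j$ only if $t_i$ lies in a certain arc of $\R/\Z$ of length $6\theta$. Since $6N\theta<1$, we can choose $t_1,t_2,\dots$ in turn so that each $\Sigma_i$ misses all the previous ones.

\smallskip
\textit{Step 3: the pinched pair.} In $\overline B_R\setminus\{0\}$ define
\[
f=e^{-1/r^2}+\sum_ig_i,\qquad V=\Vb+\sum_iw_i,\qquad
U(x)=\min\Big(\{\Ub(x)\}\cup\{W_i(x):\ |x-x^i|\leq L_i\}\Big),
\]
and set $f=V=U=0$ at the origin. By Lemma \ref{local}(iii) and Lemma \ref{back}(a), each derivative of $f$ is bounded by a negative power of $r$ times $e^{-h/r}$. Hence $f\in C^\infty(\overline B_R)$, and $f>0$ except at the origin.

The function $U$ is continuous away from the origin, because $W_i>\Ub$ on $\partial B(x^i,L_i)$. By Lemma \ref{local}(iii),
\[
\tfrac12\Vb\leq V\leq2\Vb,\qquad\tfrac12\Ub\leq U\leq\Ub .
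\]
Lemma \ref{back}(a) then shows that $U$ and $V$ are $o(r^2)$ at the origin. It also shows that, for small $R$, $V\leq U$ and $\max_{\overline B_R}V<\min_{\partial B_R}U$.

In $\Sigma_i$ we have $V=\Vb+w_i$ and $f=e^{-1/r^2}+g_i$, by Step 2. Near any other point different from the origin, $V=\Vb$ and $f=e^{-1/r^2}$. Since $e^{-1/r^2}=o(r^C\Vb^h)$ for every $C$, Lemma \ref{local}(ii) and Lemma \ref{back}(b),(c) give $DV\neq0$ and $\Dh V\geq f$ in $B_R\setminus\{0\}$.

Now let a test function touch $U$ from below at $x\neq0$. If $U(x)=W_i(x)$ for some $i$, then $x\in B(x^i,L_i)$ and the test function touches $W_i$ from below. The required inequality follows from Lemma \ref{local}(i) and $g_i\leq f$. Otherwise $U(x)=\Ub(x)$, so $x$ belongs to no ball $B(x^i,L_i/2)$. Then $x\notin G$, and $\Dh\Ub(x)<0\leq f(x)$ by Lemma \ref{back}(c).

At the origin, a test function touching $V$ from above has zero gradient and nonnegative Hessian. One touching $U$ from below has zero gradient and nonpositive Hessian. As $f(0)=0$, both viscosity inequalities hold there.

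Thus $V,U$ is a pinched pair, and Proposition \ref{perron} provides solutions $u_c$ in $B_R$. The functions $u_c(Rx)$ and the source $R^{h+1}f(Rx)$ have all the properties stated in the theorem.
\end{proof}

\begin{rem}
The subsolution $V$ belongs to $C^\infty(\overline B_R)$, by the argument used for $f$. So (CP) fails even when the subsolution is smooth.
\end{rem}

\section{Failure of comparison for the normalized $p$-Laplacian}\label{sec:p}

Let now $n\geq2$ and $1<p<\infty$, $p\neq2$. We write
\[
\Delta_p^Nu=\Tr\big(A(Du)D^2u\big),\qquad A(\xi)=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}.
\]
Here a simpler mechanism is available: the source generated by a compactly supported radial bump has nonzero mean, and a function with a much larger gradient responds to that mean.

Let $\phi$ be a smooth nonconstant function on $[0,\infty)$ that is constant near $0$, vanishes on $[1,\infty)$, and satisfies $(2-p)\phi'\geq0$. Set
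\[
F(y)=(p-1)\phi''(|y|)+(n-1)\frac{\phi'(|y|)}{|y|}.
\]
Where $\phi'\neq0$ we have $\Delta_p^N[\phi(|y|)]=F$. Where $\phi'=0$ also $\phi''=0$, by monotonicity, so $F$ and the Hessian of $\phi(|y|)$ vanish. The Laplacian of $\phi(|y|)$ has integral zero, and therefore
\begin{equation}\label{mean}
\int_{\R^n}F\,dy=(n-1)(2-p)\int_{\R^n}\frac{\phi'(|y|)}{|y|}\,dy>0 .
\end{equation}

\begin{lemma}\label{corr}
There are $\psi\in C_c^\infty(\R^n)$ and $m>0$ such that $\Tr(A(e_1)D^2\psi)\leq F-m\mathbf 1_{B_3}$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(\R^n)$ with $\zeta\geq\mathbf 1_{B_3}$. By \eqref{mean}, $F_0=F-m\zeta$ has positive integral for small $m>0$. Let $\Gamma$ be the standard fundamental solution of the constant coefficient operator $\mathcal L=\Tr(A(e_1)D^2\,\cdot\,)$, and let $\psi_0=\Gamma*F_0$. Then $\mathcal L\psi_0=F_0$ and $\psi_0/\Gamma\to\int F_0$ at infinity. So, as $|y|\to\infty$, $\psi_0$ tends from below to a limit $s_\infty$, which is $0$ if $n\geq3$ and $+\infty$ if $n=2$.

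Choose a ball $B'$ containing the support of $F_0$, and numbers $s_1,s_2$, such that
\[
\max_{\partial B'}\psi_0<s_1<s_2<s_\infty .
\]
Let $H$ be smooth and concave, with $H(s)=s$ for $s\leq s_1$ and $H$ constant on $[s_2,\infty)$. Outside $B'$ we have $\mathcal L[H(\psi_0)]\leq0=F_0$. It is now enough to set $\psi=\psi_0-H(s_2)$ in $B'$ and $\psi=H(\psi_0)-H(s_2)$ outside $B'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
\textit{Step 1: smooth barriers.} For small $R$, choose a maximal family of points $x^i\in\overline B_R\setminus\{0\}$ such that the balls $B(x^i,\eps_i)$ are disjoint, where $\eps_i=|x^i|^3$. The balls $B(x^i,3\eps_i)$ cover $\overline B_R\setminus\{0\}$. Let $Q_i$ be a rotation taking $x^i/|x^i|$ to $e_1$. With $\eta>0$ to be chosen, set
\[
\Ub=e^{-1/r},\qquad y^i=Q_i(x-x^i)/\eps_i,\qquad\lambda_i=\eta\,\eps_i|D\Ub(x^i)|,
\]
\[
V=\sum_i\lambda_i\phi(|y^i|),\qquad f=\sum_i\lambda_i\eps_i^{-2}F(y^i),\qquad U=\Ub+\sum_i\lambda_i\psi(y^i).
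\]
The supports of the terms have bounded overlap, and every derivative is bounded by a negative power of $r$ times $e^{-1/r}$. So $V,f,U$ are smooth in $\overline B_R$ and vanish to infinite order at the origin. The terms of $V$ live in disjoint balls. Hence $\Delta_p^NV=f$ where $DV\neq0$, while $D^2V=0$ and $f=0$ where $DV=0$.

Fix $x\neq0$ and put $\mu=\eta\,r^{-5}\Ub(x)$. Below, $o(1)$ refers to $R\to0$ with $\eta$ fixed. For the boundedly many indices that contribute at $x$ we have $|x-x^i|\leq Cr^3$, so
\[
\lambda_i\eps_i^{-2}=(1+o(1))\mu,\qquad x^i/|x^i|=\hat x+o(1).
\]
Moreover $|DU-D\Ub|\leq C\eta|D\Ub|$ and $|D^2\Ub|\leq Cr^{-4}\Ub=o(1)\mu$. For small $\eta$ it follows that $DU\neq0$ and $|A(DU)-A(x^i)|\leq C\eta+o(1)$. Since $y^i\in B_3$ for at least one $i$, Lemma \ref{corr} gives
\[
\Delta_p^NU\leq f-\big(m-C\eta-o(1)\big)\mu\leq f,
\]
if we fix first $\eta$ and then $R$ small. Finally $|V|+|U-\Ub|\leq Cr\,\Ub$, so for small $R$
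\[
c_1:=\max_{\overline B_R}V<\min_{\partial B_R}U=:c_2 .
\]

\smallskip
\textit{Step 2: two solutions.} For $\alpha>0$ let
\[
\mathcal L_\alpha u=\Delta u+(p-2)\frac{\Di u}{|Du|^2+\alpha}.
\]
For $w=U$ and $w=V$ the Hessian vanishes at all critical points. So the continuous functions $\alpha|D^2w|/(|Dw|^2+\alpha)$ decrease pointwise to zero as $\alpha\downarrow0$, and uniformly by Dini's theorem. Hence there are numbers $\delta_\alpha\to0$ such that
\[
\mathcal L_\alpha V>f-\delta_\alpha,\qquad\mathcal L_\alpha U<f+\delta_\alpha\qquad\text{in }\overline B_R .
\]
The problems $\mathcal L_\alpha u^\pm_\alpha=f\pm\delta_\alpha$ in $B_R$, $u^\pm_\alpha=0$ on $\partial B_R$, have classical solutions \cite[Chapter 15]{GT}. By the strict inequalities above, neither $V-u^-_\alpha$ nor $u^+_\alpha-U$ has an interior maximum. Therefore
\[
u^-_\alpha(0)\geq-c_1>-c_2\geq u^+_\alpha(0).
\]
The ellipticity constants of $\mathcal L_\alpha$ do not depend on $\alpha$. By the maximum principle and the Krylov-Safonov estimate up to the boundary \cite[Chapter 9]{GT}, the functions $u^\pm_\alpha$ are uniformly bounded and equicontinuous in $\overline B_R$. Along a sequence $\alpha\to0$ they converge uniformly to functions $u^\pm$ that vanish on $\partial B_R$ and satisfy $u^-(0)>u^+(0)$.

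The coefficient matrix of $\mathcal L_\alpha$ converges to $A(\xi)$ locally uniformly for $\xi\neq0$. So $u^\pm$ satisfy the viscosity inequalities for all test functions with nonzero gradient. It remains to treat those with zero gradient, which we do by a standard argument. Suppose, for instance, that $u=u^\pm$ is touched from above at $x^0$ by $\varphi$, with $D\varphi(x^0)=0$ and $E^*(0,D^2\varphi(x^0))<f(x^0)$. By slightly increasing the Hessian, we may assume that $\varphi$ is a quadratic polynomial with invertible Hessian $X$ and that the contact is strict. For small $\xi$ the function $u-\varphi-\xi\cdot x$ has a local maximum at some point $x_\xi$, with $x_\xi\to x^0$ as $\xi\to0$, and this is a maximum over a fixed ball around $x^0$. Since $E^*(0,X)<f(x_\xi)$, the gradient of the test function must vanish at $x_\xi$, that is, $x_\xi=x^0-X^{-1}\xi$. These points fill a neighbourhood of $x^0$, so
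\[
u(x)-u(x')\leq\tfrac12X(x-x')\cdot(x-x')
\]
for all $x,x'$ near $x^0$. Hence $u$ is constant near $x^0$ and $X\geq0$. It follows that $f(x^0)>E^*(0,X)\geq0$. But $u$ is a uniform limit of solutions of uniformly elliptic equations with right-hand sides tending to $f$. Touching it from above by $u(x^0)+s|x-x^0|^2$ and passing to the approximating equations gives $f(x^0)\leq Cs$ for all $s>0$, a contradiction. The supersolution inequality is symmetric.

Thus $u^+$ and $u^-$ are distinct viscosity solutions, and a dilation takes them to the unit ball.
\end{proof}

\begin{rem}
The results above leave the following cases open. Lemma \ref{local} needs a direction orthogonal to both gradients, so it says nothing about \eqref{eq} with $f\geq0$ in the plane. For finite $p$ we do not know whether uniqueness can fail with $f\geq0$. Finally, both constructions use the source in an essential way, and they do not decide (SCP) for $p$-harmonic functions in dimension $n\geq3$; see \cite{CZ,LiW} for that problem.
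\end{rem}

\end{document}
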